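\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\def\ip#1{\left\langle #1 \right\rangle}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\RP{\overline{\mathbb R}}
\def\O{{\rm O}}
\def\W{{\mathcal W}}
\def\St{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newenvironment{proof_of}[1]{\medskip\noindent{\bf Proof of #1: }}
  {\hfill$\blacksquare$\bigskip}

\begin{document}
\title[Spectral Radii and Graph Decoration]{The Realization of
Spectral Radii by Graph Decoration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a number greater than $3/\sqrt2$ is the spectral radius of
a finite graph if and only if it is a totally real algebraic integer
which none of its conjugates exceeds in modulus. The construction uses
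decorations whose response can be prescribed at all the conjugate
energies at once. As a consequence, every Salem number greater than $2$
is the stretch factor of a pseudo-Anosov map.
\end{abstract}
\maketitle

\section{Introduction}

The spectral radius of a finite graph $\Gamma$ is the largest eigenvalue
$\|A_\Gamma\|$ of its adjacency matrix. It obeys two evident
restrictions: it is an algebraic integer with only real conjugates, and
no conjugate exceeds it in modulus. Positive numbers with these
properties are called {\it totally real weak Perron numbers}. We prove
here that above $3/\sqrt2=2.1213\ldots$ there is no other restriction.

The problem of describing the spectral radii of graphs goes back to the
work of Hoffman \cite{Ho}. It has returned in the theory of equiangular
lines, where the answer for a given angle depends on whether a certain
number is such a radius \cite{JP,JTYZZ,Sch}. Several relaxations of the
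problem have been solved. Lind \cite{Li} characterized the spectral
radii of non-negative integer matrices which need not be symmetric.
Estes \cite{Es} showed that every totally real algebraic integer is
{\it some} eigenvalue of a graph, and Salez \cite{Sa} that the graph may
be a tree. Shearer \cite{Sh} showed that every number above
$\sqrt{2+\sqrt5}=2.0581\ldots$ is a {\it limit} of spectral radii. The
related problem for the stretch factors of Thurston's construction was
solved {\it up to powers} by Pankau \cite{Pa} and by Liechti and Pankau
\cite{LP}. An exact description is available below $\sqrt{2+\sqrt5}$,
where the graphs themselves are classified \cite{CDG,BN}. To our
knowledge none was known on any interval above that value. The short
interval between $\sqrt{2+\sqrt5}$ and $3/\sqrt2$ is not covered by our
result.

The starting point is the principle of Schenker and Aizenman \cite{SA}:
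a finite graph attached through a single vertex acts on the rest of the
graph only through one rational function $\gamma$ of the energy. They
fix the decoration and vary the energy, and find spectral gaps. We fix
finitely many energies, namely a given number $\lambda$ and its
conjugates, and vary the decoration. It turns out that the values of
$\gamma$ at these energies can be prescribed independently, to any
accuracy, by trees whose own spectrum stays below $\lambda$.

This produces approximate positive eigenfunctions. To make them exact we
use the fact that the algebraic integers form a lattice once all the
conjugates are recorded. A graph of spectral radius $\lambda$ is then a
non-negative solution of a system of linear equations. If there were no
solution, duality would provide an obstruction, and the decorations rule
out every obstruction.

The decorations are constructed in \S\ref{sec:decoration}. The main
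result (Theorem \ref{thm:main}) is stated and proved in
\S\ref{sec:closing}. Consequences for equiangular lines and for surface
homeomorphisms are collected in \S\ref{sec:examples}.

\section{Decorations with prescribed response}\label{sec:decoration}

In this section and the next, $\lambda>3/\sqrt2$ is a totally real weak
Perron number. Write $\lambda=\theta+1/\theta$ with $\theta>1$. The
lower bound on $\lambda$ says exactly that $\theta>2/\theta$.

The conjugates of $\lambda^2$ are positive. We denote their square roots
by
\[
  \lambda=\mu_1>\mu_2>\dots>\mu_d>0 ,
\]
and put $\mu=(\mu_1,\dots,\mu_d)$. Algebraic operations on $\R^d$ are
performed coordinatewise. As the $\mu_j^2$ are conjugate,
\begin{equation}\label{eq:galois}
  g\in\Q[t] \text{ even or odd},\quad g(\lambda)\ne0
  \quad\Longrightarrow\quad g(\mu_j)\neq 0 \text{ for all } j .
\end{equation}

The {\it response} of a finite tree $T$ with root $\O$
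is\footnote{Here $\ip{x|B|y}$ is the $(x,y)$ entry of the matrix $B$.}
\[
  w_T(t) \ = \ \ip{\O|(t-A_T)^{-1}|\O} .
\]
In the notation of \cite{SA} this is $1/\gamma(t)$. Suppose that $\O$ is
joined by an edge to an outside vertex carrying the value $v$. The
eigenvalue equation at energy $t$ is then solved on $T$ by
\begin{equation}\label{eq:extension}
  u(y) \ = \ v \ip{y|(t-A_T)^{-1}|\O} , \qquad u(\O)=w_T(t)\,v .
\end{equation}
This solution is positive if $v>0$ and $t>\|A_T\|$. If $T$ is obtained
by joining the roots of $T_1,\dots,T_k$ to a new root, the Schur
complement formula gives
\begin{equation}\label{eq:join}
  w_T(t) \ = \ \frac{1}{t-\sum_i w_{T_i}(t)} .
\end{equation}
It also shows that $\|A_T\|<t$ whenever all $\|A_{T_i}\|<t$ and the
denominator is positive.

We call $T$ a {\it decoration} if $\|A_T\|<\lambda$. Its response is a
ratio of two characteristic polynomials of forests. Each is even or odd,
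and neither vanishes at $\lambda$. By \eqref{eq:galois},
\begin{equation}\label{eq:nonzero}
  w_T(\mu_j) \text{ is finite and non-zero, for every decoration $T$
  and every } j .
\end{equation}
Let $\W\subset\R^d$ consist of $0$ and the vectors
$w_T=(w_T(\mu_j))_{j\le d}$ of all decorations.

\begin{prop}\label{prop:dense}
The closure of $\W$ contains $(1/\theta,\theta)\times\R^{d-1}$.
\end{prop}

Let $\RP=\R\cup\{\infty\}$, and let $P(x)=1/(\mu-x)$. This is a
homeomorphism of $\RP^{\,d}$, with components $P_j$. By \eqref{eq:join},
if $x$ is a sum of elements of $\W$ and $x_1<\lambda$, then $P(x)\in\W$.
For instance $1/\mu=P(0)$ is the response of a single vertex, and
$P^k(0)$ that of a path.

The map $P_1$ is increasing on $[0,\theta]$ and fixes $1/\theta$ and
$\theta$. Its iterates tend to $1/\theta$ uniformly on compact subsets
of $[0,\theta)$. Its inverse is $f(r)=\lambda-1/r$, whose iterates tend
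to $\theta$ on $(1/\theta,\theta)$. We fix $\eta>0$ with
\begin{equation}\label{eq:eta}
  3\eta \ < \ \theta-2/\theta ,
\end{equation}
and then an integer $L\ge2$ so large that for all $k\ge L$
\begin{equation}\label{eq:L}
  f^k(1/\theta+\eta)>\theta-\eta , \qquad
  \prod_{i=0}^{k-1}f^i(1/\theta+\eta)>1 .
\end{equation}
The first inequality may also be written
$P_1^k(\theta-\eta)<1/\theta+\eta$.

Call $w\in\W$ {\it light} if $w_1<1/\theta+\eta$. By \eqref{eq:eta} and
\eqref{eq:L},
\begin{equation}\label{eq:light}
  w,w' \text{ light},\ k\ge L \quad\Longrightarrow\quad
  P(w) \text{ and } P^k(w+w') \text{ are light}.
\end{equation}

We first treat one energy at a time. The next lemma is a form of
Shearer's greedy construction of caterpillars \cite{Sh}. Let
$\varphi=(1+\sqrt5)/2$.

\begin{lem}\label{lem:shearer}
Let $t=\vartheta+1/\vartheta$ with $\vartheta>\sqrt\varphi$. The numbers
$w_T(t)$ with $\|A_T\|<t$ are dense in $J=(1/\vartheta,M]$, where
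$M=1/\vartheta+1/t$. Hence the numbers $w_T(t)+k/t$, $k=0,1,\dots$, are
dense in $(1/\vartheta,\infty)$.
\end{lem}

\begin{proof}
Call these numbers $w_T(t)$ {\it values}. The hypothesis gives
$M<\vartheta$. Measure length in $(1/\vartheta,\vartheta)$ by $dx/h(x)$,
where $h(x)=tx-x^2-1$. The map $x\mapsto t-1/x$ preserves this length.

Long paths give values tending to $1/\vartheta$. Joining a long path and
a single vertex to a new root gives a value in
$(1/\vartheta,\vartheta)$. Its images under the iterates of
$x\mapsto1/(t-x)$ are values which approach $1/\vartheta$ in steps of
equal length. Thus the subintervals of $J$ which contain no value have
bounded length.

For $x\in J$ put $s=t-1/x$, and let $k\ge0$ be the integer for which
$x'=s-k/t$ lies in $J$. By \eqref{eq:join}, if $x'$ is a value then so
is $x$. Suppose that an open interval $I\subset J$ contains no value.
Then $k$ is constant on $I$. Otherwise $I$ would contain a point
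$1/(t-k/t-1/\vartheta)$, which is a limit of values. So $x\mapsto x'$
maps $I$ onto another open interval without values.

If $k=0$ the length of the interval is unchanged. If $k\ge1$, then
$x'\le s-1/t$ and $s\le t-1/M$, so that
\[
  t-s-x' \ \ge \ \frac2M-t+\frac1t \ =: \ c .
\]
With $r=t/\vartheta=1+\vartheta^{-2}$, the inequality $c>0$ is
equivalent to $r^2<r+1$, which holds because $\vartheta^2>\varphi$.
Therefore $h(s)-h(x')=(k/t)(t-s-x')\ge c/t$, and the length grows by a
factor of at least $1+c/(t\max h)$. Under iteration the case $k\geq 1$
occurs infinitely often, since the iterates of $x\mapsto t-1/x$ tend to
$\vartheta>M$. The lengths are thus unbounded, a contradiction.
\end{proof}

\begin{lem}\label{lem:one}
For each $j\ge2$, the coordinates $w_j$ of the light vectors are dense
in $\R$.
\end{lem}

\begin{proof}
By \eqref{eq:galois}, $\mu_j\ne2$. Suppose $\mu_j<2$. Then $P_j$ is
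conjugate to a rotation of the circle $\RP$. It has infinite order,
because $P_j^k(0)\ne0$ for $k\geq1$ by \eqref{eq:nonzero}. So the light
vectors $P^k(0)$ suffice.

Now let $\mu_j=\vartheta+1/\vartheta$ with $1<\vartheta<\theta$, and
suppose $\vartheta^2\le\varphi$. We use combs, which correspond to the
map $Q(x)=P^8(x+1/\mu)$. We claim that $Q^k(0)\in\W$, with first
coordinate at most $7/(6\sqrt2)$. By monotonicity it is enough to follow
the recursion for the first coordinate with $\lambda$ replaced by
$3/\sqrt2$. In the variable $y=\sqrt2\,x_1$ one then adds $2/3$ and
applies $y\mapsto2/(3-y)$ eight times. Each application halves
$(y-1)/(2-y)$, which equals $5$ at $y=7/6+2/3$ and $1/5$ at $y=7/6$. So
$[0,7/6]$ is invariant and all denominators are positive, as claimed.

Write $\vartheta=e^\delta$. The unimodular matrix representing $Q_j$ has
trace
\[
  2(\cosh8\delta-c\sinh8\delta), \qquad
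  c=\frac1{2\sinh2\delta}=\frac{1}{\vartheta^2-\vartheta^{-2}} .
\]
This lies in $(-2,2)$, because
$\tanh4\delta<1\le c<1/(4\delta)<\coth4\delta$. Hence $Q_j$ is conjugate
to a rotation, again of infinite order by \eqref{eq:nonzero}. For a
fixed large $n$ the vectors $P^nQ^k(0)$, $k\ge1$, are light, and their
$j$th coordinates are dense.

Finally suppose $\vartheta^2>\varphi$. Take an open interval
$I\ni\vartheta$ with closure in $(1/\vartheta,\theta)$. By Lemma
\ref{lem:shearer}, there are vectors $x=w_T+k/\mu$ with $\|A_T\|<\mu_j$
whose coordinates $x_j$ form a dense subset of $I$. They satisfy
$x_1\le x_j$, as the response decreases above the spectrum. So $P^n(x)$
is light for all large $n$, uniformly in $x$. Since $\vartheta$ is the
repelling fixed point of $P_j$, the sets $P_j^n(I)$ exhaust
$\RP\setminus\{1/\vartheta\}$.
\end{proof}

\begin{proof_of}{Proposition \ref{prop:dense}}
We show by induction on $j$ that the coordinates $(w_2,\dots,w_j)$ of
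the light vectors are dense. The case $j=2$ is Lemma \ref{lem:one}. The
inductive step follows the pattern of Goursat's lemma: either the new
coordinate is independent of the old ones, or it is a function of them.

Let $I=\{2,\dots,j-1\}$, and let $Z$ be the closure in
$\RP^{\,I}\times\RP$ of the set of pairs $(w_I,w_j)$ with $w$ light. It
is compact, and projects onto $\RP^{\,I}$ by induction. By
\eqref{eq:light} it is invariant under $P$, and it contains $P^L(z+z')$
whenever $z,z'\in Z$ are not both infinite in the same coordinate. Let
$\infty_I=(\infty,\dots,\infty)$.

Suppose first that $Z$ contains a point $(\infty_I,b)$ with $b$ finite.
Add light vectors to it and apply $P^L$. By Lemma \ref{lem:one} we get
$\{a\}\times\RP\subset Z$, where $a=P^L(\infty_I)=P^{L-1}(0)_I$ is
finite. Adding light vectors to these points and applying $P^L$ once
more, we see that $Z$ is the whole space.

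It remains to exclude the possibility that $(\infty_I,\infty)$ is the
only point of $Z$ over $\infty_I$. Assume this. The vector
$c=P^{-L}(\infty)=1/P^L(0)$ is finite, by \eqref{eq:nonzero}. Let
$(a,b)\in Z$ be finite, and choose a point $(c_I-a,b')\in Z$. Applying
$P^L$ to their sum gives $b+b'=c_j$. Thus $b'$ is finite, and the same
argument shows that $(a,b)$ is the only point of $Z$ over $a$. Write
$b=\psi(a)$. The domain $D\subset\R^I$ of $\psi$ is dense. By
compactness of $Z$, the set $D$ is open and $\psi$ is continuous.

Suppose that $a+a'=a''+a'''$, with all four points in $D$. Then
\[
  \psi(a)+\psi(a') \ = \ \psi(a'')+\psi(a''') .
\]
Indeed, if $P^L(a+a')\in D$ then $P_j^L$ maps both sides to
$\psi(P^L(a+a'))$, and the general case follows by continuity. So
$\psi(a+h)-\psi(a)$ depends only on $h$. As $D$ is open and dense, this
function of $h$ is defined everywhere, additive, and continuous at $0$.
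Hence $\psi(a)=\ell\cdot a+\ell_0$ on $D$, and $\ell\ne0$ by Lemma
\ref{lem:one}. Invariance of $Z$ under $P$ now gives the identity of
rational functions
\[
  \ell_0+\sum_{i\in I}\frac{\ell_i}{\mu_i-a_i}
  \ = \ \frac1{\mu_j-\ell_0-\ell\cdot a} .
\]
Comparing poles, we see that exactly one $\ell_i$, $i \in I$, is
non-zero. Letting $a_i\to\infty$ gives $\ell_0=0$. Then $\ell_i^2=1$ and
$\mu_i=\ell_i\mu_j$, which contradicts $\mu_i>\mu_j>0$. The induction is
complete.

Applying a high power of $P$ to the light vectors, we conclude that the
closure of $\W$ contains $\{1/\theta\}\times\R^{d-1}$. Add to these
points the vectors $w_T+k/\mu$ which Lemma \ref{lem:shearer} provides
for $t=\lambda$. It follows that every point of
$(2/\theta,\theta)\times\R^{d-1}$ is a limit of sums of elements of
$\W$. So for each $n\ge1$ the closure of $\W$ contains
$(P_1^n(2/\theta),\theta)\times\R^{d-1}$. Finally,
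$P_1^n(2/\theta)\to1/\theta$.
\end{proof_of}

\section{An exact closing principle}\label{sec:closing}

We now pass from approximate responses to an exact eigenvalue.

\begin{thm}\label{thm:main}
A number $\lambda>3/\sqrt2$ is the spectral radius of a finite simple
graph if and only if it is a totally real weak Perron number. In that
case the graph may be taken connected and bipartite.
\end{thm}

{\noindent\bf Remarks:}
\begin{itemize}
\item Necessity is immediate, since the conjugates of an eigenvalue of a
symmetric integer matrix are again eigenvalues.
\item We look for the entries of the eigenvector among the lattice
points of a cone, as Lind did for non-symmetric matrices \cite{Li}. The
symmetry imposes linear matching equations. Assembling a finite graph
from a rational solution of such equations is a known device; see
\cite{Bo,El}. The task here is to show that a non-negative solution
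exists.
\end{itemize}

We begin with the matching equations. The sets
\[
  \Lambda_0=\{g(\mu): g\in\Z[t]\text{ even}\}, \qquad
  \Lambda_1=\{g(\mu): g\in\Z[t]\text{ odd}\}
\]
are lattices of full rank in $\R^d$, because $\lambda^2$ is an algebraic
integer of degree $d$. They satisfy
$\mu\Lambda_\eps\subset\Lambda_{1-\eps}$.

A {\it piece} is a finite tree, properly coloured by $0$ and $1$, in
which some of the leaves are designated {\it terminals} and at least one
vertex is not a terminal. A {\it solution} on it is a function $u$ from
the vertices to $\R^d$ with
\[
  \sum_{y\sim x}u(y)=\mu\,u(x) \quad\text{at every non-terminal } x .
\]
It is {\it positive} if its first coordinate is positive at every
vertex. It is {\it $N$-integral} if $u(x)\in N^{-1}\Lambda_\eps$ at the
vertices of colour $\eps$, and {\it integral} if this holds with $N=1$.
In bases of $\Lambda_0$ and $\Lambda_1$ the equations have integer
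coefficients. So the integral solutions form a lattice of full rank in
the space of all solutions. The same holds for the solutions which
vanish at both ends of a given edge.

The {\it state} of $u$ on an oriented edge $e=(x,y)$ is
$u[e]=(\eps,u(x),u(y))$, where $\eps$ is the colour of $x$. Integrality
of states is defined as for solutions. The {\it reverse} of
$s=(\eps,v,v')$ is $\bar s=(1-\eps,v',v)$, and the {\it ratio} of $s$ is
$v'_1/v_1$.

\begin{lem}\label{lem:dual}
Suppose that no connected bipartite graph has spectral radius $\lambda$.
Then for each $N$ there is a real function $F_N$ on the $N$-integral
states, with $F_N(\bar s)=-F_N(s)$, which has the following property. If
$u$ is a positive $N$-integral solution with $\|u\|_\infty\le N$, on a
piece with degrees at most $N$, then
\begin{equation}\label{eq:dual}
  \sum_{e}F_N(u[e]) \ > \ 0 ,
\end{equation}
the sum being over the edges pointing to terminals.
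\end{lem}

\begin{proof}
Call such a piece with such a solution a {\it star} if it has only one
non-terminal vertex. There are finitely many stars. Assign to each the
integer vector $\sum_e(\delta_{u[e]}-\delta_{\overline{u[e]}})$, indexed
by states.

Suppose $0$ is in the convex hull of these vectors. Then a non-trivial
combination with non-negative integer coefficients vanishes. Take the
corresponding numbers of copies of the stars, and regard their edges as
half-edges. Each state occurs as often as its reverse, so the half-edges
can be joined in pairs with mutually reverse states. We obtain a finite
bipartite multigraph on which the first coordinate of $u$ is a positive
eigenvector with eigenvalue $\lambda$.

To remove multiple edges, take $k$ larger than all the multiplicities,
and replace each vertex $x$ by vertices $(x,a)$, $a\in\Z/k\Z$. Replace
the $i$th edge between $x$ of colour $0$ and $y$ by the edges
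$(x,a)\sim(y,a+i)$. The eigenvector lifts. By the Perron--Frobenius
theorem every component of this simple graph has spectral radius
$\lambda$, contrary to the hypothesis.

Hence some linear functional $\phi$ is positive on all the vectors. Put
$F_N(s)=\phi(\delta_s)-\phi(\delta_{\bar s})$. Then \eqref{eq:dual}
holds for stars. For a general piece, sum over the non-terminal
vertices; the inner edges cancel.
\end{proof}

We shall work in the open set
\[
  \St \ = \ \{(\eps,v,v') : \ v_1>0,\ \ 1/\theta<v'_1/v_1<\theta\},
\]
which is invariant under reversal. A {\it cap state} is a state
$(\eps,v,w_Tv)$, where $v_1>0$ and $T$ is a decoration. If a positive
solution has this state on an edge pointing to a terminal, we can
{\it cap} the edge: we replace the terminal by the root of $T$, and
extend the solution by \eqref{eq:extension}. It remains positive.
Proposition \ref{prop:dense} shows that
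\begin{equation}\label{eq:caps}
  \text{every state in $\St$ is a limit of cap states.}
\end{equation}

We often single out one terminal of a piece. Its edge, oriented away
from it, is the {\it input}. The edges pointing to the other terminals
are the {\it outputs}. Such a piece is {\it mixing} if:
\begin{enumerate}
\item[(i)] every integral state of the proper colour is the input state
of an integral solution;
\item[(ii)] on each output, every integral state of the proper colour is
taken by an integral solution which vanishes at both ends of the input.
\end{enumerate}
A piece is {\it plain} if all its leaves are terminals and its degrees
are at most three. A vertex of degree three is a {\it fork}.

\begin{lem}\label{lem:free}
Let $e$ be an output of a plain piece. Suppose that the last three forks
on the way from the input to $e$ are spaced at distances $L$ and $L+1$,
in either order. Then any integral states on the input and on $e$, of
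the proper colours, are taken simultaneously by an integral solution. By
linearity, the same holds for real states and solutions.
\end{lem}

\begin{proof}
Solve outward from the input. At a vertex of degree two the next value
is determined. At a fork one of the next two values is free, and
determines the other. Integrality is preserved throughout. Along a path
without forks, $u_k=U_k(\mu)u_1-U_{k-1}(\mu)u_0$, where $U_0=0$, $U_1=1$
and $U_{k+1}=tU_k-U_{k-1}$. Any two consecutive polynomials $U_k$
generate the unit ideal of $\Z[t]$.

Let the three forks be $p_1,p_2,p_3$, at distances $k$ and $k'=k\pm1$.
Let $a$ and $a'$ be the free values just after $p_1$ and $p_2$ in the
direction of $e$. Then
\[
  u(p_3) \ = \ U_{k'}(\mu)\,a'-(U_{k'-1}U_k)(\mu)\,a
  +(U_{k'-1}U_{k-1})(\mu)\,u(p_1) .
\]
The polynomials $U_{k'}$ and $U_{k'-1}U_k$ generate the unit ideal.
Taking the even part of a B\'ezout identity, we may give each
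coefficient the parity of the polynomial it multiplies. So integral $a$
and $a'$ can be chosen to give $u(p_3)$ any integral value. The value
just after $p_3$ is free. The remaining path to $e$ acts bijectively on
integral states.
\end{proof}

\begin{lem}\label{lem:pieces}
There is a finite union of closed balls $C\subset\St$, invariant under
reversal, such that for every $s\in\St$:
\begin{enumerate}
\item[(a)] some plain mixing piece has a positive solution with input
state in $\St$ and all output states equal to $s$;
\item[(b)] some mixing piece has a positive solution with input state
$s$ and all output states in the interior of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a path of length $k$ which ends at a fork, and a solution with
ratio $r$ on its first edge. The ratios on the two edges leaving the
fork add up to $f^k(r)$. If they are equal, each is $g_k(r)=f^k(r)/2$.
Put
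\[
  J_-=[1/\theta,\,1/\theta+\eta], \qquad J_+=[1/\theta+\eta,\,\theta/2] .
\]
By \eqref{eq:eta} and \eqref{eq:L}, for $k\ge L$ the map $g_k$ sends
$J_+$ into its interior, and the map $g_k^{-1}(r)=P_1^k(2r)$ sends $J_-$
into its interior.

(a) Take the spherically symmetric tree with three levels of forks,
spaced at distances $L$ and $L+1$. Let the input end at the first fork,
and let eight paths of the same large length lead from the last forks to
the terminals. This piece is mixing, by Lemma \ref{lem:free}. Put the
state $s$ on all the outputs and solve backward. If the final paths are
long enough, the ratio on their first edges lies in $J_-$. The same then
holds on the edges leaving the earlier forks. The input has ratio
$P_1(2r)$ with $r\in J_-$, which lies in $(1/\theta,\theta)$. All the
ratios are positive.

(b) We first construct branches which bring any value to one fixed
state. Let $R_n$ be the spherically symmetric tree which starts from a
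root of degree one and has $2n$ levels of forks, at successive distances
$L,L+1,L,L+1,\dots$. The edges leaving the last forks are outputs. For a
spherically symmetric solution, the pair of values on an output is
$B(\mu)^n$ applied to the pair on the first edge. Here $B(t)$ is a
$2\times2$ matrix of determinant $1/4$, whose entries are even or odd
polynomials over $\Q$.

The map $g_{L+1}\circ g_L$ has fixed points $r_\pm$ in the interiors of
$J_\pm$. They give two solutions at energy $\lambda$ which are positive
at every vertex, and eigenvectors $(1,r_\pm)$ of $B(\lambda)$. The
eigenvalues satisfy $\kappa_+>1$, by \eqref{eq:L}, and
$\kappa_-=1/(4\kappa_+)<1$. In particular $(0,1)$ is not an eigenvector
of $B(\lambda)$. By \eqref{eq:galois} it is not an eigenvector of any
$B(\mu_j)$.

For $j\ge2$, either $B(\mu_j)$ has two non-real eigenvalues of modulus
$1/2$, or it has a real eigenvalue of modulus at most $1/2$. In both
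cases there is $r_j\in\R$ with $B(\mu_j)^n(1,r_j)\to0$. Let
$\mathbf r=(r_-,r_2,\dots,r_d)$ and $\mathbf e=(1,0,\dots,0)$. Given
$v\in\R^d$ with $v_1>0$, consider the symmetric solution on $R_n$ which
starts with the values
\begin{equation}\label{eq:branch}
  v, \qquad \mathbf r\,v+\kappa_+^{-n}(r_+-r_-)\,\mathbf e .
\end{equation}
In the first coordinate this pair is
$(v_1-\kappa_+^{-n})(1,r_-)+\kappa_+^{-n}(1,r_+)$. So the solution is
positive for large $n$, and its output values tend to
$(\mathbf e,r_+\mathbf e)$, locally uniformly in $v$. We let $C$ be the
union of small closed balls about the two states
$(\eps,\mathbf e,r_+\mathbf e)$, together with their reverses.

Now start a path with the input state $s$, of ratio $r$. Mark on it a
vertex $p_1$ at a distance $k$ such that $f^k(r)>\theta-\eta$. Mark
$p_2$ and $p_3$ at further distances $L$ and $L+1$, and end the path
with one more edge $e_*$. Identify each $p_i$ with the root of a copy of
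$R_n$. Solve outward, using \eqref{eq:branch} on each copy.

As $n\to\infty$ the values along the path converge. In the limit, by
\eqref{eq:L} and induction on $i$, the edge of the path which leaves
$p_i$ has ratio in
\[
  (\theta-\eta-r_-,\ \theta-r_-) \ \subset \ (1/\theta+\eta,\ \theta) .
\]
So for some $n\ge2$ the solution is positive, its state on $e_*$ lies in
$\St$, and all the other output states lie in the interior of $C$.

By Lemma \ref{lem:free} and \eqref{eq:caps}, an arbitrarily small change
of this solution, keeping the input fixed, makes the state on $e_*$ a
cap state. Cap $e_*$. We check that the resulting piece is mixing. For
(i), use Lemma \ref{lem:free} to make the solution vanish at both ends
of $e_*$, and extend it by zero to the decoration. For (ii), apply Lemma
\ref{lem:free} to the subtree which begins with the edge entering the
third last fork before the given output. Prescribe zero on that edge,
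and extend the solution by zero.
\end{proof}

\begin{proof_of}{Theorem \ref{thm:main}}
Suppose that there is no such graph, and take $F_N$ from Lemma
\ref{lem:dual}. We shall show that $F_N$, suitably normalized, tends to
zero weakly, and then that this contradicts the normalization.

By \eqref{eq:caps} there is a cap state in the interior of $C$. The
corresponding decoration, with one terminal added, is a piece with a
positive solution. Approximate this by $N$-integral solutions. By
\eqref{eq:dual}, $F_N$ does not vanish identically on $C$ when $N$ is
large. We may therefore normalize so that
\begin{equation}\label{eq:normal}
  \max_C F_N \ = \ \max_C|F_N| \ = \ 1 .
\end{equation}
Let $c_N$ be the covolume of $N^{-1}(\Lambda_0\times\Lambda_1)$ in
$\R^{2d}$. Along a subsequence, the measures
$c_N\sum_{s\in C}F_N(s)\delta_s$ converge weakly to a measure
$F(s)\,ds$ on $C$. Here $|F|\le1$ and $F(\bar s)=-F(s)$ almost
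everywhere.

We need an averaging formula. Given a mixing piece, let $\mathcal H$ be
the space of solutions vanishing at both ends of the input, and let
$\mathcal L\subset\mathcal H$ be the lattice of integral ones. Let
$\rho$ be a continuous probability density on $\mathcal H$ with compact
support. Write $\mathbb E_N$ for the average over $h\in N^{-1}\mathcal L$
with weights proportional to $\rho(h)$. Suppose that $N$-integral
solutions $u_N$ converge to $u$, and that $e$ is an output with
$(u+h)[e]$ in the interior of $C$ for all $h\in\operatorname{supp}\rho$.
Then
\begin{equation}\label{eq:average}
  \mathbb E_N\,F_N\big((u_N+h)[e]\big) \ \longrightarrow \
  \int F\big((u+h)[e]\big)\,\rho(h)\,dh .
\end{equation}
To see this, note that by (ii) the map $h\mapsto h[e]$ sends
$\mathcal L$ onto $\Lambda_\eps\times\Lambda_{1-\eps}$. So $\mathcal L$
is the direct sum of the kernel and a copy of that lattice. Sum first
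over the kernel. These are Riemann sums, and they show that the
probability of each lattice value $\xi$ of $h[e]$ is
$c_N(\rho_e(\xi)+o(1))$, uniformly in $\xi$. Here $\rho_e$ is the
density of the image of $\rho$, which is continuous with compact
support. Now \eqref{eq:average} follows from \eqref{eq:normal} and the
weak convergence.

We next show that $F=0$. Let $s$ be a Lebesgue point of $F$ in the
interior of $C$. Take the piece and the solution $u$ of Lemma
\ref{lem:pieces}(a), and let $\rho$ be supported sufficiently near $0$.
The reverse of the input state lies in $\St$. By \eqref{eq:caps} and
(i), there are solutions $u'$ arbitrarily close to $u$ for which the
reversed input is a cap state. Cap that edge, so that only the outputs
lead to terminals. Approximate $u'$ by $N$-integral solutions $u_N$ on
the capped piece. The elements of $\mathcal H$ extend by zero to the
decoration, and \eqref{eq:dual} applies to $u_N+h$ for large $N$. By
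\eqref{eq:average},
\[
  \sum_{\text{outputs } e}\ \int F\big((u'+h)[e]\big)\,\rho(h)\,dh
  \ \ge \ 0 .
\]
Each integral is continuous in $u'$, because $\rho_e$ is continuous. So
the inequality holds for $u$ itself, whose output states all equal $s$.
Now contract $\rho$ to the origin by dilations. As $s$ is a Lebesgue
point, every integral tends to $F(s)$. Thus $F\ge0$ almost everywhere,
and since $F$ is odd under reversal, $F=0$.

Finally, choose $N$-integral states $s_N\in C$ with $F_N(s_N)=1$. Along
a further subsequence $s_N\to s\in C$. Take the piece and the solution
$u$ of Lemma \ref{lem:pieces}(b) for this $s$. By (i) and linearity
there are real solutions $u'_N\to u$ with input $s_N$. By (i) there are
also $N$-integral solutions $u''_N$ with input $s_N$. The difference
$u'_N-u''_N$ lies in $\mathcal H$, hence within $O(1/N)$ of a point of
$N^{-1}\mathcal L$. Adding this point to $u''_N$ gives $N$-integral
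solutions $u_N\to u$ whose input is exactly $s_N$. For $\rho$ supported
sufficiently near $0$, \eqref{eq:dual} and \eqref{eq:average} give
\[
  1 \ = \ F_N(s_N) \ < \ \sum_{\text{outputs } e}
  \mathbb E_N\,F_N\big((u_N+h)[e]\big) \ \longrightarrow \ 0 .
\]
This contradiction proves the theorem.
\end{proof_of}

Three comments on the hypotheses and the method are in order:
\begin{enumerate}
\item Integrality of $\lambda$ makes $\Lambda_0$ and $\Lambda_1$
lattices. The other two hypotheses are needed for Proposition
\ref{prop:dense}. At a non-real energy the response of a decoration is
confined to a half plane, and at an energy above $\lambda$ it is
positive.
\item The threshold enters through \eqref{eq:eta}, which lets a positive
solution pass through any number of forks. By a theorem of Woo and
Neumaier \cite{WN}, a connected graph of spectral radius at most
$3/\sqrt2$ has at most one cycle. The freedom of matching used in Lemma
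\ref{lem:dual} is then lost. We do not know whether the theorem holds
between $\sqrt{2+\sqrt5}$ and $3/\sqrt2$.
\item The proof uses compactness and gives no bound on the size of the
graph. It does show that a search through all graphs terminates. So for
algebraic $\lambda>3/\sqrt2$ one can decide whether a graph of spectral
radius $\lambda$ exists, and compute the smallest one if it does.
\end{enumerate}

\section{Examples and Applications}\label{sec:examples}

\subsection{Equiangular lines with a fixed angle}
Let $N_\alpha(n)$ be the largest number of lines through the origin of
$\R^n$ with common angle $\arccos\alpha$. Put
$\lambda=(1-\alpha)/(2\alpha)$, and let $k$ be the least number of
vertices in a graph of spectral radius $\lambda$. Jiang, Tidor, Yao,
Zhang and Zhao \cite{JTYZZ} proved that
$N_\alpha(n)=\lfloor k(n-1)/(k-1)\rfloor$ for large $n$ if such a graph
exists, and that $N_\alpha(n)=n+o(n)$ otherwise. Theorem \ref{thm:main}
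decides between the two cases.

\begin{cor}
Let $0<\alpha<1/(1+3\sqrt2)$. Then $\lim_{n\to\infty}N_\alpha(n)/n>1$ if
and only if $(1-\alpha)/(2\alpha)$ is a totally real weak Perron number.
\end{cor}

\subsection{Salem numbers as stretch factors}
Fried \cite{Fr} showed that the stretch factor $\tau$ of a pseudo-Anosov
map is an algebraic unit whose conjugates have moduli in
$[1/\tau,\tau]$. Which units of this kind occur is a well-known problem.
A {\it Salem number} is an algebraic integer $\tau>1$ whose other
conjugates lie in the closed unit disc, at least one of them on the
circle. It is a unit, and its only conjugates off the circle are
$\tau^{\pm1}$. Pankau \cite{Pa} proved that some power of each Salem
number is a stretch factor, and this was extended in \cite{LP}. For
$\tau>2$ no power is needed.

\begin{cor}
Let $\tau>2$ be an algebraic unit of degree greater than two, each of
whose conjugates lies on the unit circle or in $[1/\tau,\tau]$. Then
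$\tau$ is the stretch factor of a pseudo-Anosov homeomorphism of a
closed orientable surface. In particular this holds for every Salem
number greater than $2$.
\end{cor}

\begin{proof}
The algebraic integer $\beta=\tau+1/\tau+2$ exceeds $9/2$, and its
conjugates lie in $[0,\beta]$. So Theorem \ref{thm:main} applies to
$\lambda=\sqrt\beta$. Let $u$ be the positive eigenvector of the
resulting connected bipartite graph.

We apply Thurston's construction \cite{Th}. For each edge $xy$, with $x$
of colour $0$, take a rectangle of height $u(x)$ and width $u(y)$. Glue
the rectangles which share $x$ side by side, in a cyclic order. Glue
those which share $y$ top to bottom, in a cyclic order. The result is a
closed connected translation surface. The circumference of each
horizontal or vertical cylinder is $\lambda$ times its transverse width.
Twisting once in all the horizontal cylinders, or in all the vertical
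ones, gives affine homeomorphisms with derivatives
\[
  \begin{pmatrix}1&\lambda\\0&1\end{pmatrix}, \qquad
  \begin{pmatrix}1&0\\-\lambda&1\end{pmatrix} .
\]
The derivative of their composition has trace
$2-\lambda^2=-(\tau+1/\tau)$, and so has eigenvalues $-\tau^{\pm1}$. The
trace is not an integer, so the surface is not a torus. The composition
is therefore pseudo-Anosov, with stretch factor $\tau$.
\end{proof}

\subsection{An example just above $2$}
The constant $3/\sqrt2$ in Theorem \ref{thm:main} cannot be replaced by
$2$. This follows from known results (compare \cite{Sch}). For any
compact interval of length greater than $4$, there are monic integer
polynomials with all roots in the interval, whose roots are
asymptotically distributed according to its equilibrium measure
\cite{Ro,Se}. Apply this to $[-2.005,2.005]$. Some of the roots have
modulus greater than $2$. The largest modulus among the conjugates of
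such a root is a totally real weak Perron number in $(2,2.005]$.
However, the smallest spectral radius of a graph which exceeds $2$ is
$2.0065\ldots$ \cite{CDG}.

\end{document}
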